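\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb{R}}}
\newcommand\bE{{\mathbf{E}}}
\newcommand\bx{{\mathbf{x}}}
\newcommand\CL{{\mathcal L}}
\newcommand\CS{{\mathcal S}}
\newcommand\CX{{\mathcal X}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\renewcommand\Re{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Scattering for the modified KP-I equation]{Large data scattering for the defocusing modified KP-I equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite-energy solution of the defocusing modified (cubic) KP-I equation on $\R^2$ scatters in the energy space, and that the wave operators are homeomorphisms of that space. No smallness, decay or symmetry is assumed. The a priori estimates come from bilinear identities for the X-ray transform of the mass density. As the cubic power is mass-critical for wave packets, these are combined with Dodson's theorem on the planar cubic Schr\"odinger equation.
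\end{abstract}

\maketitle

\section{Introduction}

For a real-valued function $u$ of $(t,x,y)\in\R\times\R^2$, consider the defocusing modified Kadomtsev--Petviashvili I equation\footnote{This is not the integrable equation of the same name which is linked to KP-I by a Miura transform.}
\begin{equation}\label{mkp}
\CL u=\partial_x(u^3),\qquad \CL:=\partial_t+\partial_x^3-\partial_x^{-1}\partial_y^2 .
\end{equation}
Let $k=(\xi,\eta)$ be the variable dual to $\bx=(x,y)$. The free propagator $S(t)$ has symbol $e^{it\omega(k)}$, where $\omega(k)=\xi^3+\eta^2/\xi$. We write $\sigma$ both for the \textit{slope} $\eta/\xi$ and for the operator $\partial_x^{-1}\partial_y$. The $L^2$ norm and the energy
$$
E(u):=E_0(u)+\frac14\int_{\R^2}u^4,\qquad E_0(u):=\frac12\int_{\R^2}(\partial_xu)^2+(\sigma u)^2,
$$
are formally conserved, and they control the norm $\|f\|_{\bE}^2:=\|f\|_2^2+2E_0(f)$ of the real \textit{energy space} $\bE$. A solution \textit{scatters} if it approaches a free wave in $\bE$ as $t\to\pm\infty$.

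The cubic equation appears, with the opposite sign, in the work of Turitsyn and Falkovich \cite{TF} on sound in antiferromagnets. Its local theory, for data smoother than $\bE$, was developed in \cite{Saut, IN, CKS, KZ}; Kenig and Ziesler \cite{KZ} also found obstructions to solving it by contraction. Compactness methods give global weak solutions of KP-I type equations, without uniqueness \cite{Tom}. For the quadratic KP-I equation, global well-posedness in $\bE$ is due to Ionescu, Kenig and Tataru \cite{IKT}, and unconditional uniqueness to Guo and Molinet \cite{GM}.

Much less is known for long times. Hayashi, Naumkin and Saut \cite{HNS} obtained decay and asymptotics for \eqref{mkp} when the data are small in a weighted Sobolev space. The dynamics of KP-I type equations for large data is singled out as an open problem in the survey of Klein and Saut \cite{KS}. For the quadratic equations, decay of the mass in certain regions was shown in \cite{MMPP}, and Chen \cite{Chen} has recently used complete integrability to prove scattering for KP-II with large localised data. We know of no scattering result for \eqref{mkp} with large data, however smooth and localised.

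The purpose of this paper is to prove scattering for \eqref{mkp} in the whole energy space. We first recall a result on the Schr\"odinger equation, which explains why the cubic power is delicate.

\subsection{Wave packets and the cubic Schr\"odinger equation}

The scaling of \eqref{mkp} lies strictly between those of the mass and the energy, so one might expect a Morawetz inequality to suffice. However, if $u=2\Re(e^{i(k\cdot\bx+t\omega(k))}U)$ with $U$ small and slowly varying, then $U$ formally solves, in suitable coordinates,
\begin{equation}\label{nls}
i\partial_\tau U+\Delta U=|U|^2U\qquad\text{in }\R\times\R^2 .
\end{equation}
This equation is mass-critical. Thus $u$ may be uniformly small and still evolve in a fully nonlinear way, and decay of the amplitude does not by itself give scattering. We will rely on the following theorem.

\begin{theorem}[Dodson \cite{Dodson}]\label{thm:dodson}
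For each $r>0$ there is $A(r)<\infty$ such that, if $\|U(0)\|_2\le r$, the unique solution of \eqref{nls} in $C_\tau L^2\cap L^4_{\tau,\mathrm{loc}}L^4$ is global, has constant $L^2$ norm, and satisfies $\|U\|_{L^4(\R^3)}\le A(r)\|U(0)\|_2$.
\end{theorem}

The uniformity of the bound comes from the reduction to almost periodic solutions in \cite{TVZ} and the small data theory. Mass-critical Schr\"odinger equations are embedded in a similar way in the quintic KdV equation \cite{KKSV} and in the planar cubic Klein--Gordon equation, for which scattering was deduced from Theorem \ref{thm:dodson} by Killip, Stovall and Visan \cite{KSV}. The idea of using the theorem for this purpose is taken from those papers.

\subsection{Scattering for the modified KP-I equation}

By a \textit{solution} on an interval $I$ we mean any $u\in L^\infty_{\mathrm{loc}}(I;\bE)$ satisfying \eqref{mkp} in the sense of distributions.

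\begin{theorem}\label{thm:main}
Let $u_0\in\bE$. Then \eqref{mkp} has a unique solution on $\R$ with $u(0)=u_0$. It belongs to $C(\R;\bE)$, conserves mass and energy, and satisfies
\begin{equation}\label{main bound}
\|u\|_{L^4(\R^3)}\le C(\|u_0\|_\bE)
\end{equation}
for a non-decreasing function $C$. Moreover, there exist $u_\pm\in\bE$ such that
\begin{equation}\label{scatter}
\lim_{t\to\pm\infty}\|u(t)-S(t)u_\pm\|_\bE=0,
\end{equation}
and $\|u_\pm\|_2=\|u_0\|_2$, $E_0(u_\pm)=E(u_0)$.
\end{theorem}

The a priori estimates are obtained by integrating $u^2$ along lines parallel to the $x$-axis. This removes the Airy term and leaves a one-dimensional conservation law in $y$, and two such laws can be paired into a bilinear identity. The device is due to Planchon and Vega \cite{PV} for the Schr\"odinger equation, and is a form of the interaction Morawetz estimate of \cite{CKSTT}. The underlying transverse virial identity goes back to \cite{TF, Saut}.

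We use the pairing twice. Applied to a solution and itself, it shows that $\|u\|_{L^4(I\times\R^2)}^4$ grows sublinearly in $|I|$. Applied to a high and a low frequency, in the spirit of \cite{PV, IT}, it recovers the derivative in the nonlinearity and gives an $L^2$ stability estimate which is uniform in time. Theorem \ref{thm:dodson} then handles solutions of small amplitude. Here, unlike in \cite{KSV}, no approximate solutions are built: we decompose the nonlinear solution itself in $L^4(\R^3)$ and identify each piece as a weak limit.

The uniformity of these estimates has the following consequences, which are proved in $\S$\ref{sec:cor}.

\begin{corollary}\label{cor:wave}
The maps $u_0\mapsto u_\pm$ are homeomorphisms of $\bE$ onto itself. On bounded subsets of $\bE$ they are bi-Lipschitz for the $L^2$ distance.
\end{corollary}

\begin{corollary}\label{cor:flow}
The map $u_0\mapsto u$ is continuous from $\bE$ to $L^\infty(\R;\bE)$.
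\end{corollary}

\subsection*{Structure of the paper} Section 2 collects the linear estimates. The two bilinear identities are in Section 3. Section 4 deals with stability and Section 5 with solutions of small amplitude. Theorem \ref{thm:main} is proved in Section 6, and its corollaries in Section 7.

\section{Notation and preliminaries}

\subsection{Multipliers and the energy space}

Norms on $\R^2$ are written $\|\cdot\|_p$. Norms on $I\times\R^2$ are written $\|\cdot\|_{L^p(I)}$ or $\|\cdot\|_{L^qL^r}$, and $I$ is often omitted. Fourier multipliers are identified with their symbols. Fix a smooth even $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. For dyadic $N>0$ and $L\ge1$ set
$$
P_{\le N}:=\chi(\xi/N),\qquad P_N:=P_{\le N}-P_{\le N/2},\qquad Q_L:=\chi(\xi/L)\chi(\sigma/L),
$$
and $Q_{1/2}:=0$. We abbreviate $f_N:=P_Nf$ and $f^L:=(Q_L-Q_{L/2})f$. As $\operatorname{sgn}(\sigma-s)=\operatorname{sgn}(\xi)\operatorname{sgn}(\eta-s\xi)$, the boundedness of the Hilbert transform gives
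\begin{equation}\label{BV}
\|\phi(\sigma)f\|_p\lesssim(\sup|\phi|+\operatorname{Var}\phi)\|f\|_p,\qquad 1<p<\infty .
\end{equation}

Since $|\eta|=|\xi||\sigma|$, the weight $1+|\xi|+|\sigma|$ dominates $\langle k\rangle^{1/2}$, $\langle\xi\rangle^{1/3}\langle\eta\rangle^{1/3}$ and $|\omega|^{1/3}$. By Plancherel's theorem and the embedding $H^{1/3}(\R)\subset L^p(\R)$, $2\le p\le 6$, used in each variable,
\begin{gather}
\|f\|_{H^{1/2}}+\|f\|_6+\|f\|_{L^6_yL^3_x}\lesssim\|f\|_\bE,\qquad \|f\|_4\lesssim\|f\|_2^{1/4}\|f\|_\bE^{3/4},\label{sob}\\
\|S(t)f(\cdot-h)-f\|_2\lesssim(|t|^{1/3}+|h_1|+|h_2|^{1/2})\|f\|_\bE .\label{transl}
\end{gather}

\subsection{Solutions}\label{subsec:sol}

If $u$ is a solution, then $u^3\in L^\infty_{\mathrm{loc}}L^2$ by \eqref{sob}. Hence each $P_{\le N}u$ satisfies Duhamel's formula in $L^2$, and $u$ has a representative in $C(I;L^2)$ which is weakly continuous in $\bE$.

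If a sequence of solutions is bounded in $L^\infty\bE$, its time derivatives are bounded in $L^\infty H^{-2}$. A subsequence then converges at each time weakly in $\bE$ and, by Rellich's theorem, strongly in $L^3_{\mathrm{loc}}$. The limit is again a solution.

\subsection{Free waves}

We will use the dispersive and Strichartz estimates of Saut \cite{Saut},
\begin{equation}\label{str}
\|S(t)f\|_p\lesssim|t|^{2/p-1}\|f\|_{p'},\qquad \|S(t)f\|_{L^qL^r}\lesssim\|f\|_2,
\end{equation}
where $2\le p\le\infty$ and $(q,r)$ is \textit{admissible}, that is, $1/q+1/r=1/2$ and $q>2$. A computation gives
\begin{equation}\label{omega}
\nabla\omega=(3\xi^2-\sigma^2,2\sigma),\qquad \tfrac12D^2\omega(\kappa,\kappa)=3\xi\kappa_1^2+\xi^{-1}(\kappa_2-\sigma\kappa_1)^2 .
\end{equation}
On $\{\xi>0\}$ this quadratic form is positive with determinant $3$, and $\nabla\omega$ is a diffeomorphism onto its image.

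\begin{lemma}\label{lem:transv}
Suppose that $|\partial_\xi\omega(k)-\partial_\xi\omega(k')|\ge\nu$ whenever $\widehat f(k)\widehat g(k')\ne0$, and that $\widehat g$ is supported where $\eta$ lies in an interval of length $\mu$. Then
$$
\|S(t)f\,S(t)g\|_{L^2}\lesssim(\mu/\nu)^{1/2}\|f\|_2\|g\|_2 .
$$
The same holds with the roles of $\xi$ and $\eta$ exchanged.
\end{lemma}

\begin{proof}
For fixed $\eta'$, the map $(k,\xi')\mapsto(k+k',\omega(k)+\omega(k'))$ has Jacobian at least $\nu$ in modulus, and bounded multiplicity as $\omega$ is rational. Change variables, use Plancherel's theorem, and integrate in $\eta'$ with the Minkowski and Cauchy--Schwarz inequalities. The other case is identical.
\end{proof}

The next refinement of \eqref{str} follows the scheme of \cite{MVV, TVV, BV}. For a dyadic square $\tau$, let $f_\tau:=1_\tau(k)f$.

\begin{lemma}\label{lem:refined}
There is $\theta>0$ such that, if $\widehat f$ is supported in a finite union $\Omega\subset\{\xi>0\}$ of closed dyadic squares, then
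$$
\|S(t)f\|_{L^4}\lesssim_\Omega\|f\|_2^{1-\theta}a^\theta,\qquad a:=\sup_{\tau\subset\Omega}|\tau|^{-1/2}\|S(t)f_\tau\|_{L^\infty}.
$$
\end{lemma}

\begin{proof}
We may assume that $\Omega$ is one small square. Use a Whitney decomposition to write $(S(t)f)^2=\sum F_{\tau,\tau'}$, where $F_{\tau,\tau'}:=S(t)f_\tau\,S(t)f_{\tau'}$ and $\tau,\tau'$ have a common side length $\lambda$ comparable to their distance. By \eqref{omega}, $F_{\tau,\tau'}$ has space-time frequencies $(s,k)$ with $k\in\tau+\tau'$ and $s-2\omega(k/2)\sim\lambda^2$. These sets have bounded overlap.

Tao's bilinear restriction theorem holds uniformly for elliptic phases \cite[Theorem 1.1 and \S9]{Tao}. After rescaling, it states that $\|F_{\tau,\tau'}\|_{L^q}\lesssim\lambda^{2-4/q}\|f_\tau\|_2\|f_{\tau'}\|_2$ for $q>5/3$. Interpolation with $\|F_{\tau,\tau'}\|_{L^\infty}\lesssim\|\widehat f_\tau\|_1\|\widehat f_{\tau'}\|_1$ provides $p,q\in(1,2)$ such that
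$$
\|F_{\tau,\tau'}\|_{L^q}\lesssim\lambda^{2-4/q}m_\tau m_{\tau'},\qquad m_\tau:=|\tau|^{1/2-1/p}\|\widehat f_\tau\|_p .
$$
As $|F_{\tau,\tau'}|\le\lambda^2a^2$, we get $\|S(t)f\|_{L^4}^4\lesssim\sum\|F_{\tau,\tau'}\|_{L^2}^2\lesssim a^{4-2q}\sum_\tau m_\tau^{2q}$. Finally, if $\|\widehat f\|_2=1$, splitting $\widehat f$ at height $1/\lambda$ gives
$$
\sum_\tau m_\tau^{2q}\lesssim\Big(\sum_\lambda\lambda^{p-2}\int_{|\widehat f|>1/\lambda}|\widehat f|^p\Big)^{2q/p}+\sum_\lambda\lambda^{2q-2}\int_{|\widehat f|\le1/\lambda}|\widehat f|^{2q}\lesssim1 . \qedhere
$$
\end{proof}

\subsection{Waves of bounded variation}

For a compact interval $I$ and $w\in C(I;L^2)$, define
$$
[w]:=\sup_{t_0<\dots<t_n}\Big(\sum_i\|S(-t_i)w(t_i)-S(-t_{i-1})w(t_{i-1})\|_2^{4/3}\Big)^{3/4}.
$$
The dual Strichartz estimate gives $[w]\lesssim\|\CL w\|_{L^{4/3}}$, and multipliers bounded by $1$ do not increase $[w]$. The following is a quantitative form of the embedding $V^p\subset U^q$; see \cite{HHK}.

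\begin{lemma}\label{lem:var}
Let $\Lambda\ge1$, $\|w\|_{L^\infty L^2}\le m$ and $[w]\le m\Lambda$.
\begin{enumerate}
\item[(i)] If $(q,r)$ is admissible, then $\|w\|_{L^qL^r}\lesssim m\Lambda^{4/(3q)}$.
\item[(ii)] Let $w'$ satisfy the same hypotheses with $m'$ in place of $m$. If $\|S(t)f\,S(t)g\|_{L^2}\le B\|f\|_2\|g\|_2$ for $f,g$ with the Fourier supports of $w,w'$, then $\|ww'\|_{L^2}\lesssim Bmm'\Lambda^{2/3}$.
\item[(iii)] For $l\ge0$ there is a partition of $I$ into $O((2^l\Lambda)^{4/3})$ intervals $[t_i,t_{i+1})$ such that the function $w_l$ equal to $S(t-t_i)w(t_i)$ on each of them satisfies $\|w-w_l\|_{L^4}\lesssim2^{-2l/3}m\Lambda^{1/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t_0=\min I$, and let $t_{i+1}$ be the first time after $t_i$ at which $S(-t)w(t)$ has moved a distance $2^{-l}m$. There are $O(n_l)$ such times, where $n_l:=(2^l\Lambda)^{4/3}$. Then $w=\sum_l d_l$, where $d_0:=w_0$ and $d_l:=w_l-w_{l-1}$ consist of $O(n_l)$ pieces of free waves of norm $O(2^{-l}m)$. Hence
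$$
\|d_l\|_{L^qL^r}\lesssim n_l^{1/q}2^{-l}m,\qquad\|d_ld'_{l'}\|_{L^2}\lesssim B(n_l+n_{l'})^{1/2}2^{-l-l'}mm',
$$
and it remains to sum geometric series.
\end{proof}

In particular, let $u$ be a solution and let $T$ be a multiplier bounded by $1$ and supported in $|\xi|\le2N$. Then $[Tu]\lesssim N\|u\|_{L^4}^3$, so
\begin{equation}\label{tail}
\|Tu\|_{L^\infty L^2}\le m\quad\Longrightarrow\quad\|Tu\|_{L^4}\lesssim m+m^{2/3}N^{1/3}\|u\|_{L^4}
\end{equation}
with an absolute constant.

\section{Bilinear identities for the X-ray transform}

Let $\CX f(y):=\int_\R f(x,y)\,\ud x$. To a real function $a$ we associate the densities
$$
\rho_a:=\CX(a^2),\qquad j_a:=\CX(a\,\sigma a),\qquad e_a:=\CX((\sigma a)^2),
$$
which satisfy $j_a^2\le\rho_ae_a$. If $\CL a=\partial_xF$ and $b:=\partial_x^{-1}a$, then
\begin{align}
\partial_t\rho_a&=2\partial_yj_a+2\CX(a\,\CL a),\label{law1}\\
\partial_tj_a&=\partial_y\big(2e_a-\tfrac12\partial_y^2\rho_b\big)+\CX(a\,\partial_yF-F\,\partial_ya).\label{law2}
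\end{align}
Indeed, the Airy terms disappear on integrating by parts in $x$. For \eqref{law1} one then uses $\CX(\partial_ya\,\sigma a)=0$, which holds because $\partial_ya=\partial_x\sigma a$. In \eqref{law2} the remaining linear terms are $\CX(b_yb_{yy}-bb_{yyy})=\partial_y\CX(2b_y^2-\frac12(b^2)_{yy})$.

\subsection{Two waves with different slopes}

\begin{lemma}\label{lem:xray}
Let $L\le2^{-10}N$, and let $w,a\in C(I;L^2)$ be real with $\CL w,\CL a\in L^\infty L^2$. Suppose that $\widehat w$ is supported in $\{N/2\le|\xi|\le2N,\ N/4\le\pm\sigma\le8N\}$ for one choice of sign, and $\widehat a$ in $\{|\xi|,|\sigma|\le2L\}$. Then
$$
\frac NL\|wa\|_{L^2}^2\lesssim\|a\|_{L^\infty L^2}^2\big(\|w\|_{L^\infty L^2}^2+\|\CX(w\,\CL w)\|_{L^1_{t,y}}\big)+\|w\|_{L^\infty L^2}^2\|a\|_{L^4}\|\CL a\|_{L^{4/3}} .
$$
\end{lemma}

\begin{proof}
Both functions are Lipschitz in time with values in every $H^s$, so \eqref{law1} applies. For $n\ge0$ let $a_n:=(\sigma/4L)^na$. By \eqref{BV}, the norms of $a_n$ and $\CL a_n$ appearing in the statement are $O(2^{-n})$ times those of $a$ and $\CL a$. Set $\rho:=\sum_n\rho_{a_n}$ and $j:=\sum_nj_{a_n}$. Since $j_{a_n}=4L\,\CX(a_na_{n+1})$, we have $|j|\le4L\rho$ pointwise. By \eqref{law1},
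\begin{equation}\label{id1}
\frac{\ud}{\ud t}\iint_{y>y'}\rho_w(y)\rho(y')\,\ud y\,\ud y'=-2\int_\R(j_w\rho-\rho_wj)\,\ud y+\mathrm{Err},
\end{equation}
where $|\mathrm{Err}|\lesssim\|a\|_2^2\|\CX(w\,\CL w)\|_{L^1_y}+\|w\|_2^2\sum_n\|a_n\CL a_n\|_1$.

Fix $t,x',n$ and let $\phi(y):=a_n(t,x',y)$. Its frequencies satisfy $|\eta|\le4L^2$, so $W:=\phi w$ has frequencies in $\{\pm\sigma\ge N/8\}$. Now $\sigma W=\phi\,\sigma w+\phi'\partial_x^{-1}w$ and $\CX(w\,\partial_x^{-1}w)=0$, whence
$$
\pm\int\phi^2j_w\,\ud y=\pm\langle W,\sigma W\rangle\ge\frac N8\int\phi^2\rho_w\,\ud y .
$$
Integrating in $x'$ and summing in $n$ gives $\pm\int(j_w\rho-\rho_wj)\gtrsim N\int\rho_w\rho$. The result follows on integrating \eqref{id1} in time, as $\sup_x a^2\lesssim L\rho$ by Bernstein's inequality.
\end{proof}

\subsection{The nonlinear equation}

The term $\rho_b$ in \eqref{law2} is not controlled by the energy, so low frequencies have to be removed. The resulting error is small enough to leave a power gain.

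\begin{proposition}\label{prop:mor}
Let $\|u_0\|_\bE\le R$. There is a solution $u$ on $\R$ with $u(0)=u_0$, $\|u(t)\|_2\le\|u_0\|_2$ and $E(u(t))\le E(u_0)$, such that
\begin{equation}\label{mor}
\|u\|_{L^4(I)}^4\lesssim_R|I|^{35/36}\qquad\text{whenever }|I|\ge1 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\Pi_n:=1_{|\xi|\le n}$. Since $\Pi_n\bE\subset H^1\cap L^\infty$, the map $u\mapsto\Pi_n\partial_x(u^3)$ is locally Lipschitz on $\Pi_n\bE$. Thus
$$
\CL u=\Pi_n\partial_x(u^3),\qquad u(0)=\Pi_nu_0,
$$
has a local solution in $C(\Pi_n\bE)\cap C^1H^{-1}$. Its $L^2$ norm is constant, and
$$
\frac{\ud}{\ud t}E_0(u)=\langle\partial_x^3u-\partial_y\sigma u,u^3\rangle=-\frac{\ud}{\ud t}\frac14\int u^4,
$$
so it is global and bounded in $\bE$. By the compactness argument of $\S$\ref{subsec:sol} and lower semicontinuity, it suffices to prove \eqref{mor} for this $u$, uniformly in $n$.

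Set $\delta:=|I|^{-2/3}$, $\ell:=1_{|\xi|\le\delta}u$ and $a:=u-\ell$. Then \eqref{law1} and \eqref{law2} hold with $F=1_{\delta<|\xi|\le n}(u^3)$, as one sees by mollifying in $y$. The projection in $F$ can be moved onto $a$ inside $\CX$, and so
\begin{align*}
\partial_t\rho_a&=2\partial_yj_a+2\CX(u^3\partial_x\ell),\\
\partial_tj_a&=\partial_y\big(2e_a+\tfrac12\CX(u^4)-\CX(u^3\ell)-\tfrac12\partial_y^2\rho_b\big)+2\CX(u^3\partial_y\ell).
\end{align*}
If $g$ has frequencies $|\xi|\le\delta$, then \eqref{sob} and Bernstein's inequality give
\begin{equation}\label{low}
\|u^3g\|_1\le\|u\|_{L^6_yL^3_x}^3\|g\|_{L^2_yL^\infty_x}\lesssim\delta^{1/2}\|g\|_2 .
\end{equation}
Moreover $\|\partial_x\ell\|_2+\|\partial_y\ell\|_2\lesssim\delta$ and $\int\rho_b\lesssim\delta^{-2}$. Let $r:=|I|^{5/6}$, $\gamma(y):=r\arctan(y/r)$ and
$$
\mathcal M(t):=-\iint\gamma(y-y')j_a(y)\rho_a(y')\,\ud y\,\ud y'=O(r).
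$$
As $0\le\gamma'\le1$ and $|\gamma'''|\lesssim r^{-2}$,
\begin{align*}
\mathcal M'=\iint\gamma'(y-y')\Big(2e_a(y)\rho_a(y')-2j_a(y)j_a(y')&+\tfrac12\CX(u^4)(y)\rho_a(y')\Big)\,\ud y\,\ud y'\\
&+O(\delta^{1/2}+r^{-2}\delta^{-2}+r\delta^{3/2}).
\end{align*}
The first two terms have a non-negative integral, since $\gamma'$ is even and $j_a^2\le\rho_ae_a$. For $i\in\mathbb Z$ let $p_i$, $q_i$ and $s_i$ be the integrals of $u^4$, $a^2$ and $|u^3a|$ over the strip $\R\times[i,i+1]$, and let $D:=\sum_ip_iq_i$. We have shown that $\int_ID\,\ud t\lesssim|I|^{5/6}$.

By H\"older's inequality, $s_i^2\le q_i\|u\|_6^6\lesssim q_i$. Also $s_i\lesssim p_i$, because $1_{|\xi|>\delta}$ is bounded on $L^4_x$. Thus $s_i\lesssim D^{1/3}$. Localising the embedding $H^{1/2}\subset L^4$ to the strips gives $\sum_ip_i^{1/2}\lesssim\|u\|_{H^{1/2}}^2\lesssim1$. Therefore, by \eqref{low},
$$
\|u(t)\|_4^4\le\sum_is_i+\|u^3\ell\|_1\lesssim D^{1/6}+\delta^{1/2},
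$$
and \eqref{mor} follows from H\"older's inequality in time.
\end{proof}

\section{Stability in $L^2$}

For a compact interval $I$, let $\CS=\CS(I,R)$ be the set of solutions on $I$ with $\|u\|_{L^\infty\bE}+\|u\|_{L^4}\le R$. It is invariant under spatial translations. In this section implicit constants may depend on $R$, but not on $I$.

\begin{proposition}\label{prop:stab}
If $u,\tilde u\in\CS$ and $t_0\in I$, then $\|u-\tilde u\|_{L^\infty L^2}\lesssim\|u(t_0)-\tilde u(t_0)\|_2$.
\end{proposition}

We write $z:=u-\tilde u$, $m:=\|z\|_{L^\infty L^2}$ and $V:=u^2+u\tilde u+\tilde u^2$, so that $\CL z=\partial_x(Vz)$. The proof consists in improving the exponent in the statement
\begin{equation}\label{H}
\|P_N(u^3-\tilde u^3)\|_{L^{4/3}}\lesssim\langle N\rangle^{-\beta}m\qquad\text{for all $u,\tilde u\in\CS$ and all dyadic $N>0$.}
\end{equation}

\subsection{The initial estimate}

Let $v\in\CS$ and $N\ge1$. As $\|v_N\|_{L^\infty L^2}\lesssim N^{-1}$, \eqref{tail} gives $\|v_N\|_{L^4}\lesssim N^{-1/3}$. Since $P_N$ annihilates $(P_{\le N/16}v)^3$, it follows that $\|P_N(v^3)\|_{L^{4/3}}\lesssim N^{-1/3}$, and so $[v_N]\lesssim N^{2/3}$. Lemma \ref{lem:var} now yields $\|v_N\|_{L^{8/3}L^8}\lesssim N^{-1/6}$, and it also bounds $P_{\le1}v$. Thus
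\begin{equation}\label{83}
\|v\|_{L^{8/3}L^8}\lesssim1,\qquad\|Vz\|_{L^{4/3}}\lesssim\big(\|u\|_{L^{8/3}L^8}^2+\|\tilde u\|_{L^{8/3}L^8}^2\big)m,
\end{equation}
the second bound being H\"older's inequality. In particular \eqref{H} holds for $\beta=0$.

\subsection{The improvement}

\begin{lemma}\label{lem:improve}
Assume \eqref{H} for some $\beta\in\{0,3/10\}$, and let $\alpha:=(1-\beta)/3$. For $N\ge1$ set
$$
B_N:=\sup_{v\in\CS}\|v\,z_N\|_{L^2}+N^{2\alpha-1}m .
$$
Then, for $N\ge2^{10}$,
\begin{align}
\|P_N(Vz)\|_{L^{4/3}}&\lesssim\textstyle\sum_{N/4\le L\le4N}B_L,\label{a}\\
\|\CX(z_N\CL z_N)\|_{L^1_{t,y}}&\lesssim N^{2\alpha}mB_N,\label{b}\\
B_N&\lesssim\big(N^{2\alpha-1}\log N+N^{-1/2}+N^{(\alpha-\beta-1)/2}\big)m.\label{c}
\end{align}
\end{lemma}

\begin{proof}
\textit{Step 1: linear bounds.} We claim that, for $v\in\CS$ and $L\ge1$,
\begin{equation}\label{vL}
\|v^L\|_{L^\infty L^2}\lesssim L^{-1},\qquad\|\CL v^L\|_{L^{4/3}}\lesssim L^{-\beta},\qquad\|v^L\|_{L^4}\lesssim L^{\alpha-1}.
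\end{equation}
The first bound is clear, and the third follows from the other two and Lemma \ref{lem:var}. For the second we may take $L\ge2$, and write
$$
Q_L-Q_{L/2}=\chi(\sigma/L)P_L+\sum_{M\le L/2}\big(\chi(\sigma/L)-\chi(2\sigma/L)\big)P_M .
$$
The first term is unchanged by a factor $1-\chi(4\xi/L)$, and the $M$th summand by a factor $1-\chi(8\eta/(ML))$. These factors are averages of differences $g-g(\cdot-h)$, with $|h_1|$ at scale $L^{-1}$ and $|h_2|$ at scale $(ML)^{-1}$ respectively. Applying \eqref{H} to $v$ and its translates, and using \eqref{BV} and \eqref{transl},
$$
\|\CL v^L\|_{L^{4/3}}\lesssim L^{-\beta}+\sum_{M\le L}M\langle M\rangle^{-\beta}(ML)^{-1/2}\lesssim L^{-\beta}.
$$
This proves \eqref{vL}. Its last bound persists if a bounded multiplier is applied to $v^L$, and $|\xi|\lesssim L$, $|\eta|\lesssim L^2$ on the frequencies of $v^L$. Summing, we find
\begin{equation}\label{Q}
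\|(1-Q_L)v\|_{L^4}\lesssim L^{\alpha-1},\qquad\|\partial_xQ_Lv\|_{L^4}+L^{-1}\|\partial_yQ_Lv\|_{L^4}\lesssim L^\alpha .
\end{equation}
Finally, \eqref{H} and Lemma \ref{lem:var} give, for $L\ge1$ and any bounded multiplier $T$,
\begin{equation}\label{z}
[TP_{\le L}z]\lesssim L^{3\alpha}m,\qquad\|TP_{\le L}z\|_{L^4}\lesssim L^\alpha m .
\end{equation}

\textit{Step 2: proof of \eqref{a} and \eqref{b}.} Let $c:=2^{-10}$, and fix a smooth $\vartheta$ with $1_{[1/2,4]}\le\vartheta\le1_{[1/4,8]}$. Let $T$ be one of $P_N$ and $\vartheta(\pm\sigma/N)P_N$, and let $w:=Tz$, which is real. Then $T$ is convolution with a measure $\mu$ such that $\int(1+N|h_1|+N^2|h_2|)\,\ud|\mu|\lesssim1$, and the same is true of $N^{-1}\partial_xT$. Moreover, $w$ and $N^{-1}\partial_xw$ are convolutions of $z_N$ with measures of bounded mass. By translation invariance, \eqref{Q} and \eqref{z},
\begin{equation}\label{aw}
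\|aw\|_{L^2}+N^{-1}\|a\,\partial_xw\|_{L^2}\lesssim B_N\qquad\text{if $a=v$ or $a=Q_{cL}v$, with $v\in\CS$, $L\ge N$.}
\end{equation}

Define $V_L$ as $V$, with $Q_{cL}u$ and $Q_{cL}\tilde u$ in place of $u$ and $\tilde u$. Its frequencies satisfy $|\xi|\le4cL$, so $T(V_Lz_L)=0$ for $L>8N$. Setting $z':=P_{\le8N}z$, we have
$$
T(Vz)=T(V_Nz')+TG,\qquad G:=(V-V_N)z'+\sum_{L>8N}(V-V_L)z_L .
$$
Each $V-V_L$ is a sum of products $a\,(1-Q_{cL})v$, with $a$ as in \eqref{aw}. As $\sum_{L\ge N}L^{2\alpha-1}\lesssim N^{2\alpha-1}$, \eqref{Q}, \eqref{z} and \eqref{aw} give
\begin{equation}\label{G}
\|G\|_{L^{4/3}}\lesssim N^{2\alpha-1}m,\qquad\sup_h\|w\,G(\cdot-h)\|_{L^1}\lesssim N^{2\alpha-1}mB_N .
\end{equation}
Only the $z_L$ with $N/4\le L\le4N$ contribute to $P_N(V_Nz')$, and for these $\|V_Nz_L\|_{L^{4/3}}\lesssim B_L$. This proves \eqref{a}.

Since $Tz'=w$, integration by parts in $x$ yields
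$$
\CX(w\,\CL w)=\tfrac12\CX(w^2\partial_xV_N)-\CX(\partial_xw\,[T,V_N]z')+\CX(w\,\partial_xTG),
$$
where
$$
[T,V_N]z'(\bx)=-\int\!\!\int_0^1h\cdot\nabla V_N(\bx-sh)\,z'(\bx-h)\,\ud s\,\ud\mu(h).
$$
The last term is controlled by \eqref{G}. In the other two, $\nabla V_N$ is a sum of products $a\nabla a'$ of functions of the form $Q_{cN}v$. We pair $a$ with $w$ or $\partial_xw$ in $L^2$ using \eqref{aw}, and put the two remaining factors in $L^4$ using \eqref{Q} and \eqref{z}. For each of the three choices of $T$, the outcome is
\begin{equation}\label{src}
\|\CX(w\,\CL w)\|_{L^1_{t,y}}\lesssim N^{2\alpha}mB_N,
\end{equation}
which contains \eqref{b}.

\textit{Step 3: proof of \eqref{c}.} Let $v\in\CS$. By \eqref{Q} and \eqref{z}, $\|z_N(1-Q_{cN})v\|_{L^2}\lesssim N^{2\alpha-1}m$, so it remains to consider $v^L$ with $1\le L\le cN$. Write $z_N=w_++w_-+w_0$, where $w_\pm:=\vartheta(\pm\sigma/N)z_N$.

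The frequencies of $w_0$ satisfy $|\sigma|\le N/2$ or $|\sigma|\ge4N$, so $|\partial_\xi\omega|\ge N^2/2$ there by \eqref{omega}. Those of $v^L$ satisfy $|\partial_\xi\omega|\le12L^2$ and $|\eta|\le4L^2$. Lemmas \ref{lem:transv} and \ref{lem:var}, with $\Lambda\sim N^{3\alpha}$, give
$$
\|v^Lw_0\|_{L^2}\lesssim\frac LN\,L^{-1}m\,N^{2\alpha}=N^{2\alpha-1}m .
$$
For $w_\pm$, Lemma \ref{lem:xray}, \eqref{vL} and \eqref{src} give
$$
\|v^Lw_\pm\|_{L^2}^2\lesssim N^{-1}L^{-1}(m^2+N^{2\alpha}mB_N)+N^{-1}L^{\alpha-\beta}m^2 .
$$
Sum over $L$, noting that $\alpha\ne\beta$. This bounds $B_N$ by the right-hand side of \eqref{c} plus a multiple of $(N^{2\alpha-1}mB_N)^{1/2}$. The extra term can be absorbed, as $B_N$ is finite.
\end{proof}

\subsection{Proof of Proposition \ref{prop:stab}}

For $\beta=0$ we have $\alpha=1/3$, and \eqref{c} reads $B_N\lesssim mN^{-1/3}\log N$. By \eqref{a}, \eqref{H} then holds with $\beta=3/10$; bounded $N$ are covered by the case $\beta=0$. Now $\alpha=7/30$, so \eqref{c} gives $B_N\lesssim N^{-1/2}m$, and \eqref{b} gives
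$$
\|z_N\|_{L^\infty L^2}^2\le\|z_N(t_0)\|_2^2+O(N^{-1/30}m^2),\qquad N\ge2^{10}.
$$
Suppose that $u$ and $\tilde u$ have norm at most $\eps$ in $L^{8/3}L^8$. Estimating $P_{\le N_0}z$ by \eqref{str} and \eqref{83}, we obtain for large $N_0$
$$
m^2\lesssim\|z(t_0)\|_2^2+(N_0^2\eps^4+N_0^{-1/30})m^2 .
$$
The last term is absorbed by choosing $N_0$ and then $\eps$ in terms of $R$. In general, \eqref{83} allows us to split $I$ into $O(1)$ intervals on which the smallness holds, and we iterate. \qed

\begin{corollary}\label{cor:gwp}
Every solution is a restriction of a global solution, which is determined by its value at any one time. It lies in $C(\R;\bE)$, conserves mass and energy, and satisfies \eqref{mor}.
\end{corollary}

\begin{proof}
By \eqref{sob}, any solution on a compact interval belongs to some $\CS(I,R)$. This gives uniqueness, so all solutions are those of Proposition \ref{prop:mor}. As the initial time is arbitrary, the inequalities for the mass and energy are equalities. Since $u\in C(\R;L^4)$ by \eqref{sob}, the norm $\|u(t)\|_\bE$ is continuous, and weak continuity becomes strong continuity.
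\end{proof}

\section{Solutions of small amplitude}

\begin{proposition}\label{prop:small}
For each $R>0$ there are $\eps,K>0$ with the following property. If $u$ is a solution on $I=[t_0,t_1]$ with
$$
\|u\|_{L^\infty\bE}\le R\qquad\text{and}\qquad\sup_{t\in I}\|S(t-t_0)u(t_0)\|_4\le\eps,
$$
then $\|u\|_{L^4(I)}\le K$.
\end{proposition}

The proof uses a profile decomposition in the tradition of \cite{Bourgain, MV}, applied to functions of space and time.

\subsection{Frames}

A \textit{frame} is a sequence $(t_n,\bx_n,k_n,\lambda_n)$ with $0<\lambda_n\to0$ and $k_n\to k_\infty=(\xi_\infty,\eta_\infty)$, where $\xi_\infty>0$. It defines coordinates
$$
s:=\lambda_n^2(t-t_n),\qquad Y:=\lambda_n\big(\bx-\bx_n+(t-t_n)\nabla\omega(k_n)\big),
$$
and we identify it with the isometries of $L^4(\R^3)$ given by
$$
g_n\Phi(t,\bx):=\lambda_ne^{i(k_n\cdot(\bx-\bx_n)+(t-t_n)\omega(k_n))}\Phi(s,Y).
$$
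Let $\omega_n(\kappa):=\lambda_n^{-2}\big(\omega(k_n+\lambda_n\kappa)-\omega(k_n)-\lambda_n\kappa\cdot\nabla\omega(k_n)\big)$. These functions converge smoothly on compact sets to $q(\kappa):=\frac12D^2\omega(k_\infty)(\kappa,\kappa)$. A change of variables gives unitary operators $\Gamma_n$ on $L^2$ such that $g_n(e^{is\omega_n}\phi)=S(t)\Gamma_n\phi$. In particular $e^{is\omega_n}$ obeys \eqref{str} uniformly in $n$, and
\begin{equation}\label{conv}
e^{is\omega_n}\phi\to e^{isq}\phi\quad\text{in }L^4(\R^3),\qquad\phi\in L^2 .
\end{equation}
For $\widehat\phi\in C_c^\infty$ this follows by dominated convergence from $\|e^{is\omega_n}\phi\|_4^4\lesssim\langle s\rangle^{-2}$, and in general by density.

Two frames are \textit{orthogonal} if $\|g_n\Phi\,g_n'\Psi\|_{L^2}\to0$ for all $\Phi,\Psi\in L^4$. They are \textit{equivalent} if $g_n^{-1}g_n'\Psi$ converges in $L^4$ for every $\Psi\in L^4$.

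\begin{lemma}\label{lem:frames}
Any two frames are orthogonal or equivalent along a subsequence. If $g_n^j$ are finitely many pairwise orthogonal frames, $\Phi^j,\Psi\in L^4$ and $w_n:=2\Re\sum_jg_n^j\Phi^j$, then
\begin{equation}\label{dec}
\|w_n\|_{L^4}^4\to6\sum_j\|\Phi^j\|_{L^4}^4,\qquad(g_n^j)^{-1}w_n\rightharpoonup\Phi^j,\qquad\int w_n^3\,\overline{g_n^j\Psi}\to3\int|\Phi^j|^2\Phi^j\overline\Psi .
\end{equation}
Moreover $(\Gamma_n^j)^{-1}\Gamma_n^i\phi\rightharpoonup0$ in $L^2$ for $i\ne j$ and $\phi\in L^2$.
\end{lemma}

\begin{proof}
For the dichotomy it suffices to consider $\Phi,\Psi\in C_c$. The two systems of coordinates are related by $(s',Y')=(r_n^2s+c_n,\ r_nY+sa_n+b_n)$, where $r_n=\lambda_n'/\lambda_n$ and $a_n=r_n\lambda_n^{-1}(\nabla\omega(k_n')-\nabla\omega(k_n))$, and
$$
\|g_n\Phi\,g_n'\Psi\|_{L^2}^2=r_n^2\int|\Phi(s,Y)|^2|\Psi(s',Y')|^2\,\ud s\,\ud Y .
$$
This tends to zero if $r_n\to0$, and by symmetry if $r_n\to\infty$. It also does if $r_n\sim1$ and $|a_n|+|b_n|+|c_n|\to\infty$, since the set of relevant $s$ then has measure $o(1)$. Otherwise we may assume that all the coefficients converge. By \eqref{omega}, $\kappa_n:=(k_n'-k_n)/\lambda_n$ is then bounded. The phases of the two frames differ by $\kappa_n\cdot Y+s\omega_n(\kappa_n)$ plus a constant, so the frames are equivalent along a subsequence.

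In \eqref{dec}, terms involving two different frames vanish in the limit by H\"older's inequality. The phase of a single frame is a linear function of $(s,Y)$ whose gradient tends to infinity. By the Riemann--Lebesgue lemma only the non-oscillating terms survive, and these are the ones displayed.

Finally, let $\phi_*$ be a weak limit point of $(\Gamma_n^j)^{-1}\Gamma_n^i\phi$. Then $e^{isq^j}\phi_*$ is a weak limit point of $(g_n^j)^{-1}g_n^i(e^{is\omega_n^i}\phi)$. It vanishes by \eqref{conv} and orthogonality, so $\phi_*=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:small}}

Fix $K>0$ and suppose that no $\eps$ has the stated property. After translating and shortening the intervals, we find solutions $u_n$ on $I_n=[0,T_n]$ with
$$
\|u_n\|_{L^\infty\bE}\le R,\qquad\|u_n\|_{L^4(I_n)}=K,\qquad\sup_{t\in I_n}\|S(t)u_n(0)\|_4\to0 .
$$
We will bound $K$ in terms of $R$, which proves the proposition. We pass to subsequences freely.

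\medskip
\textit{Step 1: $\sup_{I_n}\|u_n(t)\|_4\to0$.} Suppose instead that $\|u_n(t_n)\|_4\gtrsim1$ with $t_n\in I_n$. By \eqref{sob}, $\|Q_Lu_n(t_n)\|_4\gtrsim1$ for some fixed $L$, and hence $\|Q_Lu_n(t_n)\|_\infty\gtrsim1$. After spatial translations, $u_n(t_n)$ therefore has a non-zero weak limit. By Corollary \ref{cor:gwp} and $\S$\ref{subsec:sol}, $u_n(t_n+\cdot)$ converges to a global solution $u$ of constant positive mass.

If $t_n\to T<\infty$, then $u(-T)$ is the weak limit of $u_n(0)$, which is zero. This is impossible, so $t_n\to\infty$ and $\|u\|_{L^4((-\infty,0])}\le K$. Testing Duhamel's formula against a free wave, and using the weak convergence of the cubes in $L^{4/3}$, we get
$$
P_{\le N}u(t)=\int_{-\infty}^tS(t-t')P_{\le N}\partial_x(u^3)\,\ud t',\qquad t\le0 .
$$
Thus $\|u(t)\|_2\lesssim N\|u\|_{L^4((-\infty,t])}^3+RN^{-1}$. Letting $t\to-\infty$ and then $N\to\infty$ gives a contradiction again.

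\medskip
\textit{Step 2: decomposition.} Fix a dyadic $\delta\le1$ with $\delta K^3\le R$. Let $v_n:=1_{I_n}(t)u_n$, and split $v_n=\ell_n+w_n$ with $\ell_n:=1_{|\xi|<\delta}v_n$. Let also $h_n:=1_{\delta\le|\xi|<2\delta}v_n$. By \eqref{tail} there is an absolute constant $C_0$ such that
\begin{equation}\label{C0}
\|\ell_n\|_{L^4},\ \|h_n\|_{L^4}\le C_0R .
\end{equation}
We claim that there are at most countably many pairwise orthogonal frames $g_n^j$, with $\xi_\infty^j\ge\delta$, and functions $U^j\in L^4$, such that \eqref{dec} holds for this $w_n$ with $U^j$ in place of $\Phi^j$.

Let $\eps'>0$. We approximate $w_n$ in $L^4$, with total error at most $\eps'$, in three stages. First, let $\Omega:=[\delta,N]\times[-N^2,N^2]$ with $N$ dyadic and large. Applying \eqref{tail} to the regions $\max(|\xi|,|\sigma|)\sim L\ge N$ gives $\|w_n-2\Re(1_\Omega v_n)\|_{L^4}\lesssim_{R,K}N^{-1/3}$. Second, by Lemma \ref{lem:var}(iii), $1_\Omega v_n$ is close to a sum of boundedly many terms $1_J(t)S(t)f$, where $J$ is an interval, $\|f\|_2\le R$ and $\widehat f$ is supported in $\Omega$.

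Third, as long as $\|S(t)f\|_{L^4}$ exceeds a given tolerance, Lemma \ref{lem:refined} provides a unit vector $e$ with $|\langle f,e\rangle|\gtrsim1$, of the form
$$
\widehat e(k)=|\tau|^{-1/2}1_\tau(k)e^{-i(k\cdot\bx_*+t_*\omega(k))},\qquad\tau\subset\Omega .
$$
Replacing $f$ by $f-\langle f,e\rangle e$ lowers $\|f\|_2^2$ by a fixed amount, so this process stops after boundedly many steps. Altogether, $w_n$ is within $\eps'$ of a sum of terms $2\Re(c\,1_JS(t)e)$, where $|c|\le R$ and the number of terms is independent of $n$.

Follow one such term as $n\to\infty$. If $\tau=k_n+\lambda_n[0,1]^2$ with $\lambda_n\to0$, then $S(t)e=g_n(e^{is\omega_n}\phi)$ for a frame $g_n$ and a fixed $\phi$. We may assume that $c$ and the rescaled endpoints of $J$ converge, so by \eqref{conv} the term equals $2\Re g_n\Phi+o(1)$ for some $\Phi\in L^4$. Otherwise we may assume that $\tau$ is fixed. Terms of this second kind are concentrated in $L^4$ on time intervals of bounded length, up to an arbitrarily small error. On such intervals $w_n$ tends to zero in $L^4$ by Step 1, and so do the terms of the first kind. Hence the terms of the second kind have a sum of norm at most $\eps'+o(1)$, and we discard them.

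Do this for $\eps'=1/l$, $l=1,2,\dots$. By Lemma \ref{lem:frames}, each new frame is either equivalent to one already selected, and can be replaced by it, or is orthogonal to all of them, and is then selected. Along a diagonal subsequence we obtain finitely supported families $(\Phi^j_l)_j$ with
$$
\limsup_{n\to\infty}\Big\|w_n-2\Re\sum_jg_n^j\Phi_l^j\Big\|_{L^4}\le2/l .
$$
By the first limit in \eqref{dec}, these families form a Cauchy sequence in $\ell^4(L^4)$. Its limit $(U^j)_j$ has the claimed properties.

\medskip
\textit{Step 3: frames with $\xi^j_\infty=\delta$.} For such a frame, the spatial frequencies of $(g_n^j)^{-1}(w_n-h_n)$ tend to infinity, so $(g_n^j)^{-1}h_n\rightharpoonup U^j$. Summing over finitely many of them and using orthogonality,
$$
\sum_j\|U^j\|_{L^4}^4=\lim_n\int h_n\sum_j|g_n^jU^j|^2\,\overline{g_n^jU^j}\le C_0R\Big(\sum_j\|U^j\|_{L^4}^4\Big)^{3/4}.
$$
These frames therefore contribute at most $(C_0R)^4$ to $\sum_j\|U^j\|_{L^4}^4$.

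\medskip
\textit{Step 4: frames with $\xi^j_\infty>\delta$.} We omit the index $j$. We may assume that $\Gamma_n^{-1}u_n(0)\rightharpoonup\varphi$ in $L^2$. Then $\Gamma_n^{-1}\partial_xu_n(0)\rightharpoonup i\xi_\infty\varphi$, so that
\begin{equation}\label{mass}
\xi_\infty\|\varphi\|_2^2\le R^2 .
\end{equation}
We may also assume that the endpoints of $\lambda_n^2(I_n-t_n)$ converge in $[-\infty,\infty]$. Let $J$ be the open interval between the limits. Then $U$ vanishes for almost every $s\notin J$. As in Step 3, $g_n^{-1}\ell_n\rightharpoonup0$, and so $g_n^{-1}v_n\rightharpoonup U$.

Let $\widehat\phi\in C_c^\infty$ and $\psi_n:=S(t)\Gamma_n\phi$, whose frequencies lie within $O(\lambda_n)$ of $k_n$. Split $\{|\xi|<\delta\}$ according to whether or not $|\sigma-\eta_\infty/\xi_\infty|$ exceeds a small constant. By \eqref{omega}, $\partial_\eta\omega$ is separated from $\partial_\eta\omega(k_\infty)$ on the first part, and $\partial_\xi\omega$ is separated from $\partial_\xi\omega(k_\infty)$ on the second. Lemmas \ref{lem:transv} and \ref{lem:var} give $\|\ell_n\,\partial_x\psi_n\|_{L^2}=O(\lambda_n^{1/2})$. Consequently
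\begin{equation}\label{drop}
\|(v_n^3-w_n^3)\,\partial_x\psi_n\|_{L^1}\to0 .
\end{equation}

For $s\in J$ and large $n$, Duhamel's formula at time $t=t_n+\lambda_n^{-2}s$ reads
$$
\langle g_n^{-1}v_n(s),e^{is\omega_n}\phi\rangle=\langle\Gamma_n^{-1}u_n(0),\phi\rangle-\int_{-\infty}^t\int_{\R^2}v_n^3\,\overline{\partial_x\psi_n}.
$$
Both sides are uniformly bounded, and $g_n^{-1}\partial_x\psi_n\to i\xi_\infty e^{isq}\phi$ in $L^4$ by \eqref{conv}. We pass to the limit as distributions in $s$, using \eqref{drop} and \eqref{dec}, and find
$$
U(s)=e^{isq}\varphi+3i\xi_\infty\int_{-\infty}^se^{i(s-s')q}(|U|^2U)(s')\,\ud s'\qquad\text{for a.e. }s\in J .
$$
Thus $U\in C(J;L^2)\cap L^4$ solves $\partial_sU=iqU+3i\xi_\infty|U|^2U$ on $J$, and $\|U(s)\|_2\to\|\varphi\|_2$ at the left endpoint. By \eqref{omega}, an area-preserving linear change of $Y$ turns the multiplier $q$ into $-\sqrt3\Delta$. With $\tau=-\sqrt3s$, the function $(\sqrt3\xi_\infty)^{1/2}U$ then solves \eqref{nls}. Its $L^2$ norm is at most $2R$ by \eqref{mass}, so Theorem \ref{thm:dodson} gives
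$$
\|U\|_{L^4}\le A(2R)\|\varphi\|_2 .
$$

\textit{Step 5: conclusion.} The last assertion of Lemma \ref{lem:frames} and Bessel's inequality give $\sum_j\|\varphi^j\|_2^2\le R^2$. Combining this with \eqref{C0}, \eqref{dec} and Steps 3 and 4,
$$
K\le C_0R+\Big(6\sum_j\|U^j\|_{L^4}^4\Big)^{1/4}\le\big(3C_0+2A(2R)\big)R .
$$
Any larger $K$ therefore has the required property. \qed

\section{The proof of Theorem \ref{thm:main}}

By Corollary \ref{cor:gwp}, only the space-time bound and the assertions on $u_\pm$ remain. The symmetry $(t,x)\mapsto(-t,-x)$ reduces them to positive times. Let $R$ be the bound for $\|u\|_{L^\infty\bE}$ provided by the conservation laws. All constants below depend only on $R$.

\subsection{The space-time bound}

We separate the recent and the distant past in Duhamel's formula, as in \cite{MS}. Let $\eps,K$ be as in Proposition \ref{prop:small}. By \eqref{sob} and \eqref{transl}, the function $t\mapsto\|S(t)u_0\|_4$ is uniformly H\"older continuous, and by \eqref{str} it is bounded in $L^4(\R)$. Hence it exceeds $\eps/4$ on only $O(1)$ of the intervals $[i,i+1]$. Each of these contributes $O(1)$ to \eqref{main bound}, by \eqref{sob}. The rest of $[0,\infty)$ consists of $O(1)$ intervals, and we fix one of them, $I$.

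Choose $N$ so that $\|(1-P_{\le N})f\|_4\le\eps/4$ whenever $\|f\|_\bE\le2R$. Let $T\ge1$, $[t_0-T,t_0]\subset I$ and $t\ge t_0$. Then
$$
P_{\le N}\big(S(t-t_0)u(t_0)-S(t)u_0\big)=\Big(\int_0^{t_0-T}+\int_{t_0-T}^{t_0}\Big)S(t-t')P_{\le N}\partial_x(u^3)\,\ud t'=:D_1+D_2 .
$$
Since $\|u\|_3^3\le\|u\|_2\|u\|_4^2$, \eqref{mor} gives $\int_J\|u\|_3^3\,\ud t\lesssim|J|^{71/72}$ for $|J|\ge1$. By \eqref{str} and a dyadic decomposition in $t_0-t'$,
$$
\|D_1\|_\infty\lesssim N\int_0^{t_0-T}\frac{\|u(t')\|_3^3}{t_0-t'}\,\ud t'\lesssim NT^{-1/72}.
$$
Also $\|D_1\|_2\le2R$, as $D_1$ is a difference of two free waves. We can therefore fix $T$ so that $\|D_1\|_4\le\eps/4$. Next, by \eqref{str}, the bound $\|u(t')\|_4\lesssim1$ and H\"older's inequality,
$$
\|D_2\|_4\lesssim N\int_{t_0-T}^{t_0}(t_0-t')^{-1/2}\|u(t')\|_4^3\,\ud t'\lesssim NT^{1/4}\|u\|_{L^4([t_0-T,t_0])}.
$$

Let $n$ be a large integer. If $|I|\le nT$, then $\|u\|_{L^4(I)}\lesssim(nT)^{1/4}$. Otherwise, by \eqref{mor}, one of the first $n$ consecutive intervals of length $T$ in $I$ satisfies
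$$
\|u\|_{L^4([t_0-T,t_0])}^4\lesssim n^{-1}(nT)^{35/36}.
$$
Fix $n$ so that this forces $\|D_2\|_4\le\eps/4$. Then $\|S(t-t_0)u(t_0)\|_4\le\eps$ for all $t\in I$ with $t\ge t_0$, and Proposition \ref{prop:small} bounds $\|u\|_{L^4(I\cap[t_0,\infty))}$ by $K$. The remainder of $I$ has length at most $nT$. This proves \eqref{main bound}.

\subsection{Scattering}

By \eqref{main bound} and Proposition \ref{prop:stab}, solutions which are bounded by $R$ in $\bE$ satisfy
\begin{equation}\label{lip}
\|u(t)-\tilde u(t)\|_2\lesssim_R\|u(t')-\tilde u(t')\|_2\qquad\text{for all }t,t'\in\R .
\end{equation}
Moreover, for $t'>t$ and every $N\ge1$,
\begin{equation}\label{cauchy}
\|S(-t')u(t')-S(-t)u(t)\|_2\lesssim N\|u\|_{L^4([t,\infty))}^3+N^{-1}.
\end{equation}
Hence $S(-t)u(t)$ converges in $L^2$, and weakly in $\bE$, to some $u_+\in\bE$ with $\|u_+\|_2=\|u_0\|_2$.

For $f\in\bE$, let $u_{f,T}$ be the solution equal to $S(T)f$ at time $T$. The function $\|S(T)f\|_4$ is uniformly continuous and belongs to $L^4(\R)$, so it tends to zero. Thus $E(u_{f,T})\to E_0(f)$ as $T\to\infty$. Taking $f=u_+$, \eqref{lip} shows that $u_{f,T}(0)\to u_0$ in $L^2$, and hence weakly in $\bE$. By lower semicontinuity,
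$$
E(u_0)\le E_0(u_+)\le\liminf_{t\to\infty}E_0(u(t))\le\limsup_{t\to\infty}E_0(u(t))\le E(u_0).
$$
All these quantities are therefore equal. In particular $\|S(-t)u(t)\|_\bE\to\|u_+\|_\bE$, and the weak convergence is strong. This is \eqref{scatter}. \qed

\section{Corollaries}\label{sec:cor}

\subsection{Proof of Corollary \ref{cor:wave}}

Theorem \ref{thm:main} gives
\begin{equation}\label{norms}
\|u_+\|_\bE^2=\|u(t)\|_\bE^2+\tfrac12\|u(t)\|_4^4\qquad\text{for all }t,
\end{equation}
so bounded sets of data correspond to bounded sets of states. On such sets $\|u_+-\tilde u_+\|_2\sim\|u_0-\tilde u_0\|_2$, by \eqref{lip}. In particular $u_0\mapsto u_+$ is injective.

To see that it is onto, let $f\in\bE\setminus\{0\}$, $v:=u_{f,T}$ and $\eps:=\|S(t)f\|_{L^4([T,\infty))}$, which tends to zero with $1/T$. Let $X:=\|v\|_{L^4([T,T'])}$. Estimating $P_{\le N}v$ by Duhamel's formula and \eqref{str}, and the higher frequencies by \eqref{tail},
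$$
X\lesssim\eps+NX^3+N^{-1}+N^{-1/3}X .
$$
Take $N\sim1/\eps$. For large $T$, continuity in $T'$ gives $X\lesssim\eps$, and then $\|v_+-f\|_2\lesssim\eps$ by \eqref{cauchy}. It follows that $u_{f,T}(0)$, which is bounded in $\bE$, is Cauchy in $L^2$. Its limit belongs to $\bE$ and has scattering state $f$.

Finally, suppose that either a sequence of data or the corresponding sequence of states converges in $\bE$. Then both converge in $L^2$, and in $L^4$ by \eqref{sob}. By \eqref{norms}, their $\bE$ norms converge to those of the limits, so both converge in $\bE$. \qed

\subsection{Proof of Corollary \ref{cor:flow}}

Let $u_n(0)\to u(0)$ in $\bE$. It suffices to show that $u_n(t_n)-u(t_n)\to0$ in $\bE$ whenever $t_n$ converges in $[-\infty,\infty]$. By Theorem \ref{thm:main}, $S(-t_n)u(t_n)$ converges in $\bE$ to some $f$. By \eqref{lip} and \eqref{sob}, $u_n(t_n)-u(t_n)\to0$ in $L^2$ and in $L^4$. Hence $S(-t_n)u_n(t_n)\rightharpoonup f$ in $\bE$, and the conservation laws give $\|u_n(t_n)\|_\bE\to\|f\|_\bE$. The convergence is therefore strong. \qed

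\begin{thebibliography}{99}

\bibitem{BV} P. B\'egout and A. Vargas. Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation. \textit{Trans. Amer. Math. Soc.}, 359:5257--5282, 2007.

\bibitem{Bourgain} J. Bourgain. Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity. \textit{Internat. Math. Res. Notices}, (5):253--283, 1998.

\bibitem{Chen} X. Chen. Scattering for the KP-II equation. arXiv:2610.13753.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao. Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$. \textit{Comm. Pure Appl. Math.}, 57:987--1014, 2004.

\bibitem{CKS} J. Colliander, C. Kenig and G. Staffilani. On solutions for the Kadomtsev--Petviashvili I equation. \textit{Mosc. Math. J.}, 1:491--520, 2001.

\bibitem{Dodson} B. Dodson. Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$. \textit{Duke Math. J.}, 165:3435--3516, 2016.

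\bibitem{GM} Z. Guo and L. Molinet. On the well-posedness of the KP-I equation. Preprint, 2024.

\bibitem{HHK} M. Hadac, S. Herr and H. Koch. Well-posedness and scattering for the KP-II equation in a critical space. \textit{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 26:917--941, 2009.

\bibitem{HNS} N. Hayashi, P. I. Naumkin and J.-C. Saut. Asymptotics for large time of global solutions to the generalized Kadomtsev--Petviashvili equation. \textit{Comm. Math. Phys.}, 201:577--590, 1999.

\bibitem{IT} M. Ifrim and D. Tataru. Global solutions for 1D cubic defocusing dispersive equations: Part I. \textit{Forum Math. Pi}, 11:e31, 2023.

\bibitem{IKT} A. D. Ionescu, C. E. Kenig and D. Tataru. Global well-posedness of the KP-I initial-value problem in the energy space. \textit{Invent. Math.}, 173:265--304, 2008.

\bibitem{IN} R. J. I\'orio and W. V. L. Nunes. On equations of KP-type. \textit{Proc. Roy. Soc. Edinburgh Sect. A}, 128:725--743, 1998.

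\bibitem{KZ} C. E. Kenig and S. N. Ziesler. Local well posedness for modified Kadomstev--Petviashvili equations. \textit{Differential Integral Equations}, 18:1111--1146, 2005.

\bibitem{KKSV} R. Killip, S. Kwon, S. Shao and M. Visan. On the mass-critical generalized KdV equation. \textit{Discrete Contin. Dyn. Syst.}, 32:191--221, 2012.

\bibitem{KSV} R. Killip, B. Stovall and M. Visan. Scattering for the cubic Klein--Gordon equation in two space dimensions. \textit{Trans. Amer. Math. Soc.}, 364:1571--1631, 2012.

\bibitem{KS} C. Klein and J.-C. Saut. Numerical study of blow up and stability of solutions of generalized Kadomtsev--Petviashvili equations. \textit{J. Nonlinear Sci.}, 22:763--811, 2012.

\bibitem{MMPP} A. J. Mendez, C. Mu\~noz, F. Poblete and J. C. Pozo. Long time asymptotics of large data in the Kadomtsev--Petviashvili models. arXiv:2101.08921.

\bibitem{MV} F. Merle and L. Vega. Compactness at blow-up time for $L^2$ solutions of the critical nonlinear Schr\"odinger equation in 2D. \textit{Internat. Math. Res. Notices}, (8):399--425, 1998.

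\bibitem{MS} C. S. Morawetz and W. A. Strauss. Decay and scattering of solutions of a nonlinear relativistic wave equation. \textit{Comm. Pure Appl. Math.}, 25:1--31, 1972.

\bibitem{MVV} A. Moyua, A. Vargas and L. Vega. Restriction theorems and maximal operators related to oscillatory integrals in $\R^3$. \textit{Duke Math. J.}, 96:547--574, 1999.

\bibitem{PV} F. Planchon and L. Vega. Bilinear virial identities and applications. \textit{Ann. Sci. \'Ec. Norm. Sup\'er.}, 42:261--290, 2009.

\bibitem{Saut} J.-C. Saut. Remarks on the generalized Kadomtsev--Petviashvili equations. \textit{Indiana Univ. Math. J.}, 42:1011--1026, 1993.

\bibitem{Tao} T. Tao. A sharp bilinear restriction estimate for paraboloids. \textit{Geom. Funct. Anal.}, 13:1359--1384, 2003.

\bibitem{TVV} T. Tao, A. Vargas and L. Vega. A bilinear approach to the restriction and Kakeya conjectures. \textit{J. Amer. Math. Soc.}, 11:967--1000, 1998.

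\bibitem{TVZ} T. Tao, M. Visan and X. Zhang. Minimal-mass blowup solutions of the mass-critical NLS. \textit{Forum Math.}, 20:881--919, 2008.

\bibitem{Tom} M. M. Tom. On a generalized Kadomtsev--Petviashvili equation. \textit{Contemp. Math.}, 200:193--210, 1996.

\bibitem{TF} S. K. Turitsyn and G. E. Falkovich. Stability of magnetoelastic solitons and self-focusing of sound in antiferromagnets. \textit{Sov. Phys. JETP}, 62:146--152, 1985.

\end{thebibliography}

\end{document}
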